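\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\let\leq\leqslant
\let\geq\geqslant
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\def\E{\operatorname{\mathbb{E}}}
\def\Prob{\mathbb{P}}
\def\Var{\operatorname{Var}}
\def\Gnd{\mathcal{G}_{n,d}}
\def\calA{\mathcal{A}}
\def\calJ{\mathcal{J}}
\def\calK{\mathcal{K}}
\def\calW{\mathcal{W}}
\def\One{\mathbf{1}}
\def\norm#1{\lVert#1\rVert}
\let\eps=\varepsilon

\begin{document}

\title{Two-point concentration of the independence number\\ of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the independence number of a uniformly random $d$-regular graph on $n$ vertices takes one of two consecutive values with probability $1-O(d^{-1/20})$, uniformly in~$n$. Thus two-point concentration holds whenever $d\to\infty$, however slowly. In the binomial model it breaks down below average degree about~$n^{1/3}$. The proof applies the second moment method to clusters of independent sets. Their variance is bounded using Poincar\'e inequalities and the symmetry between vertices of equal degree.
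\end{abstract}

\section{Introduction}\label{s:intro}

Let $n$ and $d$ be integers with $1\leq d\leq n-1$ and $nd$ even. We write $G\sim\Gnd$ when $G$ is chosen uniformly from the simple $d$-regular graphs on $[n]=\{1,\ldots,n\}$. Our asymptotics refer to $d\to\infty$ and are uniform in~$n$. That is, all implicit constants are absolute, and $o(1)$ is bounded by a function of $d$ alone which tends to zero. We will use the parameters
\begin{equation}\label{params}
\begin{gathered}
 N=nd,\qquad L=\log d,\qquad \lambda=\frac{d}{n-1},\\
 \xi_k=\binom nk(1-\lambda)^{\binom k2},\qquad k_0=\max\{k:\xi_k\geq1\}.
\end{gathered}
\end{equation}
Here $\xi_k$ is the expected number of independent $k$-sets in the binomial model $\mathcal G(n,\lambda)$.

Greenhill, Isaev and McKay~\cite{GIM} found the expected numbers of many structures, including cliques and independent sets, in dense random graphs with given degrees. Their intended application was to limiting distributions, by way of moments. We carry out such a programme for the largest independent sets of $\Gnd$, at every density. Let $\alpha(G)$ denote the independence number of~$G$.

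\begin{thm}\label{main}
For all $n$ and $d$ there is an integer $k=k(n,d)$ such that $G\sim\Gnd$ satisfies
\[
 \Prob\bigl(\alpha(G)\in\{k,k+1\}\bigr)=1-O(d^{-1/20}).
\]
Moreover, $k=k_0+O\bigl(1+nd^{-2+o(1)}\bigr)$.
\end{thm}

For $\mathcal G(n,p)$ with constant $p$, two-point concentration is a classical result of Matula~\cite{Matula} and of Bollob\'as and Erd\H{o}s~\cite{BE}. Bohman and Hofstad~\cite{BH1} extended it to average degrees above $n^{1/3+\eps}$. An argument of Sah and Sawhney, given in~\cite{BH1}, shows that the exponent $\frac13$ cannot be lowered. When the number of edges is fixed, Bohman and Hofstad~\cite{BH2} reached average degree $n^{1/4+\eps}$. Theorem~\ref{main} shows that regular graphs have no threshold of this kind.

For $\Gnd$ with growing $d$, the asymptotic value of $\alpha(G)$ was found by Frieze and \L uczak~\cite{FL}, by Cooper, Frieze, Reed and Riordan~\cite{CFRR}, and by Krivelevich, Sudakov, Vu and Wormald~\cite{KSVW}. The first two of these papers place $\alpha(G)$ in an interval of length $o(n/d)$. For each sufficiently large \emph{fixed} $d$, Ding, Sly and Sun~\cite{DSS} proved that $\alpha(G)-n\alpha_\star+c_\star\log n$ is tight, for explicit constants $\alpha_\star(d)$ and $c_\star(d)$. Their theorem does not control the width of the distribution as $d$ varies. Together with Theorem~\ref{main}, it gives the following.

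\begin{cor}\label{tight}
There is a constant $d_0$ with the following property. For every $\eps>0$ there is $C(\eps)$ such that $\Prob\bigl(|\alpha(G)-k(n,d)|>C(\eps)\bigr)\leq\eps$ for all $n>d\geq d_0$.
\end{cor}

When $d$ is small, large independent sets occur in large families of nearly equal sets, and it is the families that must be counted. Put
\[
 W=150,\qquad \sigma=\lfloor nd^{-1.1}\rfloor,\qquad \eta=nd^{-1.3}.
\]
A \emph{core} of a graph $G$ is an independent set $K$ such that every vertex has either no neighbours or more than $W$ neighbours in~$K$. Its \emph{residue} $R$ is the set of vertices outside $K$ with no neighbour in~$K$. A \emph{$k$-cluster} is a core which is maximal under inclusion and satisfies
\[
 |R|\leq\sigma\qquad\text{and}\qquad |K|+\alpha(G[R])=k .
\]
Let $Z_k$ be the number of $k$-clusters of $G\sim\Gnd$, and let $\mu_k=\E Z_k$. Clearly $Z_k>0$ implies that $\alpha(G)\geq k$. Our second theorem shows that $\mu_k$ locates the independence number.

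\begin{thm}\label{clusters}
Suppose that $d\leq n^{0.7}$ is sufficiently large and that $|k-k_0|\leq\eta$.
\begin{itemize}\itemsep=0pt
\item[(a)] $\mu_k=\xi_k\exp\bigl(O(nd^{-2+o(1)})+o(1)\bigr)$ and $\mu_{k+1}/\mu_k=d^{-1+o(1)}$.
\item[(b)] $\Prob(\alpha(G)\geq k)\leq2\mu_k+O(d^{-3})$.
\item[(c)] If $\mu_k\geq1$ then $\Var Z_k=O\bigl(\mu_k+d^{-1/20}\mu_k^2\bigr)$.
\end{itemize}
\end{thm}

In this range $k(n,d)$ will be the last $k$ with $\mu_k\geq d^{1/2}$. We do not obtain a closed formula for it. The idea of counting clusters comes from statistical physics, and ours are a variant of the frozen configurations of~\cite{DSS} and the extended independent sets of~\cite{BH2}. Those structures ask for two neighbours where we ask for more than~$W$. The larger constant lets us deduce the rigidity of clusters from the absence of small dense subgraphs.

Theorem~\ref{main} is proved for $d>n^{0.7}$ in Section~\ref{s:large}. The remaining proofs are completed in Section~\ref{s:proofs}.

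\subsection{Outline of our approach}

The difficulty lies in Theorem~\ref{clusters}(c). Crude estimates, given in Section~\ref{s:clusters}, show that two clusters are almost always either \emph{near} (almost equal) or \emph{far} (almost disjoint). This kind of gap is well known~\cite{CE,DSS}. We must show that the expected number of far pairs is at most $(1+o(1))\mu_k^2$, and we do so without evaluating either quantity.

A Poincar\'e inequality bounds $\Var Z_k$ in terms of the effect of one switching, which replaces edges $ab,a'b'$ by $ab',a'b$. For small $d$ this bound is much too large. However, the effect of the switching changes sign when the other neighbours of $b$ and $b'$ are exchanged. It therefore has mean zero when those neighbours are redistributed at random, and a second, local, Poincar\'e inequality bounds it by the joint effect of two adjacent switchings. Repeating this step builds a \emph{ladder} of switchings. Each step costs a factor $O(d)$. It gains a factor $O(d^{-1.1})$, because the new switching has to matter to both members of a far pair. The process ends when the ladder meets itself or has logarithmic length. This is a quantitative form of the principle that fluctuations in random regular graphs come from cycles~\cite{Janson,SS}.

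The subgraph counts needed for this argument are in Section~\ref{s:switch}, and the argument itself is in Section~\ref{s:var}. It overestimates the contribution of near pairs by a power of~$n$. In Section~\ref{s:proofs} we remove this loss. For $d>n^{0.1}$ it is enough to lower $k$ by a constant. For smaller $d$ we first destroy the near pairs with a few random switchings, and then undo those switchings by Fourier analysis.

\section{Edge probabilities and large degrees}\label{s:large}

\begin{lemma}\label{edgeprob}
Suppose that $d\leq n/100$, and let $U$ be a set of $u\leq n/100$ vertices. Let $P^+,P^-$ be disjoint sets of pairs in~$U$. Suppose that the event $\calA=\{P^+\subseteq G,\ P^-\cap G=\emptyset\}$ has positive probability, and let $vw$ be another pair in~$U$. Then $\Prob(vw\in G\mid\calA)\leq2\lambda$. For large $d$ this probability is $\lambda(1+O(u/d))$, and it is $\lambda(1+O(u/n))$ if $P^+=\emptyset$.
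\end{lemma}

\begin{proof}
If $vw\in G$, choose an oriented edge $ab$ with $a,b\notin U$ and $va,wb\notin G$, and replace $vw,ab$ by $va,wb$. There are at least $N-2ud-2d^2$ choices, and each result arises at most $d^2$ times. This proves the bound $2\lambda$, even for $u\leq n/10$.

Condition on $\calA$ from now on. Put $\theta=\lambda u$ if $P^+=\emptyset$, and $\theta=u$ otherwise. Fix $w'\notin U$. By symmetry and the first bound, $(n-u)\Prob(vw'\in G)=d-O(\theta)$. So it suffices to show that $\Prob(vw\in G)-\Prob(vw'\in G)=O(\lambda\theta/d)$.

Let $T$ be the set of vertices in $(\{v\}\cup([n]\setminus U))\setminus\{w'\}$ that are adjacent to exactly one of $w,w'$. Say $t$ of them are adjacent to $w$ and $t'$ to~$w'$. Given $T$, $t$ and all pairs other than those between $T$ and $\{w,w'\}$, the neighbours of $w$ in $T$ form a uniformly random $t$-subset. Hence
\[
 \Prob(vw\in G)-\Prob(vw'\in G)=\E\Bigl[\One_{v\in T}\,\frac{t-t'}{t+t'}\Bigr].
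\]
Let $A$ count the edges between $\{w,w'\}$ and $U\setminus\{v,w\}$, and let $B$ count the common neighbours of $w,w'$ outside~$U$. If $v\in T$ then $|t-t'|\leq A$ and $t+t'\geq2d-2-2B-A$. So the fraction has absolute value at most $2A/d+\One_{B>d/4}$. The first bound gives $\E[\One_{v\in T}A]=O(\lambda\theta)$. With $j=\lceil d/4\rceil$ it also gives
\[
 \Prob(v\in T,\ B>d/4)\leq4\lambda\binom nj(2\lambda)^{2j}\leq4\lambda(50\lambda)^j=O(\lambda/n).\qedhere
\]
\end{proof}

Exposing $P^-$ first and $P^+$ afterwards, we obtain
\begin{equation}\label{compare}
 \Prob(\calA)\leq(2\lambda)^{|P^+|}(1-\lambda)^{|P^-|}\exp\bigl(O(du^3/n^2)\bigr),
 \quad\text{with equality if }P^+=\emptyset .
\end{equation}

Let $X_k$ be the number of independent $k$-sets of~$G$. In $\mathcal G(n,\lambda)$, the expected number of ordered pairs of independent $k$-sets with $j$ common vertices is $\xi_k^2\,g(j)$, where
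\[
 g(j)=\binom kj\binom{n-k}{k-j}\binom nk^{-1}(1-\lambda)^{-\binom j2}.
\]
We have $g(0)\leq1$, $g(k)=\xi_k^{-1}$ and
\begin{equation}\label{gbounds}
 g(j)\leq\Bigl(\frac{ek^2}{nj}(1-\lambda)^{-(j-1)/2}\Bigr)^{j},\qquad
 g(k-t)\leq\xi_k^{-1}\Bigl(\frac{e^2kn}{t^2}(1-\lambda)^{k-t}\Bigr)^{t}.
\end{equation}
If $d\leq0.9n$ then $k_0=\Theta(nL/d)$ and $(1-\lambda)^{k_0}=d^{-2+o(1)}$. So, for $k=(1+o(1))k_0$,
\begin{equation}\label{xiratio}
 \xi_{k+1}/\xi_k=d^{-1+o(1)}.
\end{equation}
For such $k$, the two bases in~\eqref{gbounds} are $(k/j)\,d^{-1+j/k+o(1)}$ and $(k/t)^2d^{-1+2t/k+o(1)}$. Treating values below and above $k/100$ separately, we find that
\begin{equation}\label{gap}
\begin{aligned}
 g(j)&\leq d^{-j/10} &&\text{for } kd^{-0.43}\leq j\leq0.8k,\\
 g(k-t)&\leq\xi_k^{-1}d^{-t/10} &&\text{for } kd^{-0.43}\leq t\leq0.2k.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main} for $d>n^{0.7}$]
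Let $\bar d=n-1-d$ be the degree of the complement. The case $\bar d=0$ is trivial. If $1\leq\bar d\leq n^{0.3}$ then Lemma~\ref{edgeprob}, applied to the complement, gives $\E X_4=O(n^{-0.2})$, and we take $k=2$.

Otherwise we claim that a set $P$ of pairs on $O(k_0)$ vertices is avoided by $G$ with probability $(1+O(n^{-1/4}))(1-\lambda)^{|P|}$. This is~\eqref{compare} if $d\leq n/100$, and it follows from Lemma~\ref{edgeprob} for the complement if $\bar d\leq n/100$. In the remaining range we use McKay's formula~\cite[Theorem~2.4]{McKay}, in the form of~\cite[Theorem~6.1]{GIM}. It implies that each graph on a given set of $O(\log n)$ vertices is induced with $1+O(n^{-1/4})$ times its probability in $\mathcal G(n,\lambda)$. This proves the claim. Hence, for $k=O(k_0)$,
\[
 \E X_k=(1+O(n^{-1/4}))\,\xi_k,\qquad \E X_k^2=(1+O(n^{-1/4}))\,\xi_k^2\sum_jg(j).
\]

Let $k$ be the largest integer with $\xi_k\geq n^{1/4}$. If $d\leq0.9n$ then $\xi_{k+2}=O(n^{-1/4})$ by~\eqref{xiratio}. Also $kd^{-0.43}<1$, so~\eqref{gap} gives $\sum_jg(j)\leq1+O(d^{-1/10})$. If $d>0.9n$ then $2\leq k=O(\log n)$. The inequalities $\xi_k\geq1$ and $\xi_{k+1}<n^{1/4}$ give $(1-\lambda)^{-(k-1)/2}\leq n$ and $(1-\lambda)^k\leq n^{-1.8}$. So again $\xi_{k+2}=O(n^{-1/4})$, and both bases in~\eqref{gbounds} are at most $n^{-1/10}$ for $j\leq0.8k$ and $t\leq0.2k$. In each case $k\in\{k_0-1,k_0\}$, and the inequalities of Markov and Chebyshev finish the proof.
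\end{proof}

\section{Clusters}\label{s:clusters}

From now on $d\leq n^{0.7}$ is sufficiently large, and each of $k,k_1,k_2$ is $k_0+O(\eta)$. Note that
\[
 \sigma\geq n^{0.23}-1,\qquad \eta\geq n^{0.09},\qquad \kappa:=k_0d/n=(2+o(1))L,
\]
and that $\lambda\sigma$ and $\sigma/k_0$ are $O(d^{-0.1})$. By~\eqref{xiratio} we have $|\log\xi_k|=o(\sigma)$. For $u=O(k_0)$, the error factor in~\eqref{compare} is $\exp(O(nL^3/d^2))=e^{o(\sigma)}$. We call a quantity \emph{negligible} if it is $e^{-\Omega(\sigma)}$.

\subsection{Basic properties}

A core $K$ is maximal exactly when $G[R]$ has no nonempty core. A \emph{completion} of a $k$-cluster $K$ is an independent $k$-set containing~$K$. A union of cores is a core whenever it is independent. So a cluster is the largest core inside any of its completions, and different clusters have different completions. In particular $Z_k\leq X_k$.

To \emph{peel} an independent set, repeatedly take a vertex with between $1$ and $W$ neighbours in the current set, and delete those neighbours. No vertex is taken twice, and the process ends with a core.

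Let $S(K)$ be the set of vertices with at most $2W$ neighbours in~$K$. Thus $K\cup R\subseteq S(K)$. The vertices of $S(K)\setminus K$ are called \emph{weak}. Write $e(A,B)$ for the number of adjacent pairs in $A\times B$, and put $\sigma'=\lceil\sigma/(4W)\rceil$. An independent $k$-set $I$ of $G$ is \emph{good} if
\begin{itemize}\itemsep=0pt
\item[(G1)] $e(A,B)\leq\sigma d$ for all vertex sets with $|A|\leq3k_0$ and $|B|\leq3k_0+d$;
\item[(G2)] every set of $\sigma'$ vertices outside $I$ has more than $2\sigma$ neighbours in~$I$.
\end{itemize}
Otherwise it is \emph{bad}. A cluster is good if it has a good completion~$I$. In that case it has at most $2\sigma$ weak vertices, since $\sigma'$ weak vertices outside $I$ would have at most $2W\sigma'+\sigma\leq2\sigma$ neighbours in~$I$.

A set of $t$ vertices is \emph{dense} if $1\leq t\leq10\sigma$ and it spans at least $50t$ edges. Let $D(G)$ be the largest size of a dense set, or $0$ if there is none. For any constant $C$ and $1\leq t\leq10\sigma$,
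\begin{equation}\label{densecount}
 \frac{(Cn)^t}{t!}\binom{\binom t2}{50t}(2\lambda)^{50t}\leq\bigl(O(d)\,(t\lambda)^{49}\bigr)^t\leq d^{-3t}.
\end{equation}
By Lemma~\ref{edgeprob}, this implies that $\Prob(D(G)>0)=O(d^{-3})$.

\begin{lemma}\label{exists}
If $D(G)=0$, $\alpha(G)=k$ and $G$ has a good independent $k$-set $I$, then $G$ has a $k$-cluster.
\end{lemma}

\begin{proof}
Peel $I$ to obtain a core $K_0$ with residue~$R_0$. The first $j$ vertices taken have at most $Wj$ neighbours in~$I$. So (G2) shows that there are fewer than $\sigma'$ steps, and $|I\setminus K_0|\leq W\sigma'$. The vertices of $R_0\setminus I$ have no neighbours in $K_0$, so there are fewer than $\sigma'$ of them too. Hence $|R_0|\leq\sigma$.

Let $K\supseteq K_0$ be a maximal core. Its residue lies in~$R_0$. Let $A=K\setminus I$, and let $B$ be the set of vertices of $I$ with a neighbour in~$K$. Both sets lie in $R_0$, and each vertex of $B$ has more than $W$ neighbours in~$A$. As $A\cup B$ is not dense, $|B|\leq|A|$. So $(I\setminus B)\cup A$ is a maximum independent set containing $K$, and $K$ is a $k$-cluster.
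\end{proof}

\subsection{Pairs of clusters}

A \emph{square} is a $4$-cycle in the complete graph on~$[n]$. Its two pairs of opposite vertices are its \emph{rungs}. A graph \emph{alternates} on a square if their common edges form a perfect matching of the square. To \emph{flip} the square is to replace that matching by the other one.

Let $m_0=\lceil d^2\log n\rceil$ if $d\leq n^{0.1}$, and $m_0=0$ otherwise. For $0\leq m\leq m_0$, take $m$ vertex-disjoint squares, the $i$-th on $\{4i-3,\ldots,4i\}$. We call them the \emph{fixed} squares, and write $U=[4m]$. Let $\varOmega_m$ be the set of graphs that use no edge of a fixed square and have degree $d-1$ on $U$ and $d$ elsewhere. For $H\in\varOmega_m$ and $x\in\{0,1\}^m$, form the $d$-regular graph $H^x$ by adding one matching from each fixed square, as selected by~$x$.

Choose $H$ and $x$ uniformly at random. Obtain $y$ from $x$ by changing each coordinate independently with probability~$\frac14$. Put $G_1=H^x$ and $G_2=H^y$. When $m=0$ we simply have $G_1=G_2\sim\Gnd$.

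Different values of $m$ are related as follows. For $j\leq m$, a \emph{$j$-sequence} in $H'\in\varOmega_{m-j}$ is a sequence of $j$ pairs $(ab,a'b')$ of oriented edges with $ab',a'b\notin H'$, whose $4j$ vertices are distinct and lie outside $[4(m-j)]$. Each pair defines a square with rungs $\{a,a'\}$ and $\{b,b'\}$. Since $(m^2+md)/n=O(n^{-1/2})$, every $H'$ has $(1-O(n^{-1/2}))N^{2j}$ such sequences. Adding the last $j$ matchings of $H^x$ to $H$ gives a graph in $\varOmega_{m-j}$ with a $j$-sequence. After a random relabelling outside $[4(m-j)]$, all such objects are equally likely. So a nonnegative function $\varphi$ of this object, invariant under these relabellings, has expectation
\begin{equation}\label{plant}
 \bigl(1+O(n^{-1/2})\bigr)N^{-2j}\,\E_{H'\in\varOmega_{m-j}}\sum_{j\text{-sequences in }H'}\varphi .
\end{equation}
Taking $j=m$, we see that a nonnegative graph invariant has the same expectation in $G_1$ as in $\Gnd$, up to a factor $1+O(n^{-1/2})$.

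A \emph{pair} consists of a $k_1$-cluster $K_1$ of $G_1$ and a $k_2$-cluster $K_2$ of~$G_2$. We write $R_i$ and $S_i$ for the residue of $K_i$ and for $S(K_i)$, both taken in~$G_i$. A pair is \emph{good} if both clusters are good. It is \emph{far} if
\begin{equation}\label{far}
 |(K_1\cup R_1)\cap(K_2\cup R_2)|\leq4\sigma .
\end{equation}
When $k_1=k_2$, it is \emph{near} if some completions satisfy $|I_1\setminus I_2|\leq\sigma/L$.

\begin{lemma}\label{crude}
The expected number of each of the following is negligible:
\begin{itemize}\itemsep=0pt
\item[(a)] bad independent $k$-sets of $G\sim\Gnd$;
\item[(b)] far pairs that are not good;
\item[(c)] for $k_1=k_2$, near pairs in which $K_1$ is not good, and pairs that are neither near nor far.
\end{itemize}
\end{lemma}

\begin{proof}
In (G1) there are $\exp(O(k_0L+d\log n))=e^{o(\sigma d)}$ choices for $A$ and $B$, and $\lambda|A||B|=o(\sigma d)$. So Lemma~\ref{edgeprob} shows that (G1) fails with probability at most $e^{-\sigma d}$. There are only $e^{o(\sigma d)}$ pairs of sets of size $O(k_0)$, so we may ignore this event.

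Suppose that (G2) fails for~$I$. Then there is a $\sigma'$-set $B$ whose neighbourhood $A$ in $I$ has size at most~$2\sigma$. Specify $B$, and one edge to $B$ from each vertex of~$A$. All pairs between $B$ and $I\setminus A$ are absent. Even if we use only $\sigma'(k-6\sigma)$ of these absent pairs, summing over such witnesses multiplies the bound~\eqref{compare} by at most
\begin{equation}\label{witness}
 \binom n{\sigma'}\sum_{j\leq2\sigma}\frac{(2\lambda k\sigma')^j}{j!}\,(1-\lambda)^{\sigma'(k-6\sigma)}=d^{-(0.9+o(1))\sigma'}.
\end{equation}
So the expectation in (a) is $d^{-\Omega(\sigma)}$. For given $I_1$ there are $e^{O(\sigma)}$ sets $I_2$ of the same size with $|I_1\setminus I_2|\leq\sigma/L$. This proves the first part of~(c).

For (b), we may assume by symmetry that $K_1$ is not good. Take completions $I_1,I_2$. The set $I_2\setminus U$ is independent in $G_1$, and it determines $I_2$ up to $2^{4m}=e^{o(\sigma)}$ choices. We have $4m\leq\eta$, $|I_1\cap I_2|\leq4\sigma$ and $\lambda\sigma^2=o(\sigma)$. So~\eqref{compare} bounds the expected number of such pairs of independent sets by $e^{o(\sigma)}$. A witness for $I_1$ contributes the further factor~\eqref{witness}, using the pairs between $B$ and $I_1\setminus(A\cup I_2)$.

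Finally, if a pair is neither near nor far then $|I_1\cap I_2|>2\sigma$ and $|I_1\setminus I_2|>\sigma/L$. Delete $I_2\cap U$ from $I_2$, and equally many vertices from~$I_1$. This loses a factor at most $(n+1)^{8m}=e^{o(\sigma)}$ in the count. Now~\eqref{compare} and~\eqref{gap} give the bound $e^{o(\sigma)}d^{-\sigma/(20L)}$.
\end{proof}

\section{Switching estimates}\label{s:switch}

Fix $m,x,y,k_1,k_2$. A \emph{state} is a graph $H\in\varOmega_m$ together with a far pair. Everything in this section also applies to \emph{single states}, which consist of a $d$-regular graph and one cluster~$K_1$. For these we take $m=0$ and $K_2=R_2=\emptyset$, and ignore all conditions on numbers of neighbours in~$K_2$.

Suppose that every object of some class can be transformed in at least $A$ ways, and that every outcome arises in at most $B$ ways. Then there are at least $A/B$ times as many outcomes as objects. We call $A/B$ the \emph{gain}.

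\subsection{Repairing a vertex}\label{s:repair}

We pass between states through \emph{configurations} $(H,K_1,R_1,K_2,R_2)$. In a configuration, \eqref{far} holds, $K_i\cap R_i=\emptyset$, and no edge of $G_i$ joins $K_i$ to $K_i\cup R_i$. However, a vertex outside $K_i\cup R_i$ may have at most $W$ neighbours in~$K_i$. Such a vertex is a \emph{defect}. Neighbours in $K_i$ are always taken in~$G_i$. Our configurations will satisfy
\begin{equation}\label{config}
\begin{gathered}
 |K_i|=k_0+O(\sigma),\qquad\text{at most $d+O(\sigma L)$ vertices are weak for $K_1$ or $K_2$,}\\
 \text{and (G1) holds in $H$ with $O(\sigma d)$ in place of $\sigma d$.}
\end{gathered}
\end{equation}
Good states have these properties.

Suppose that some $O(\sigma)$ vertices, including those of $U$, are declared \emph{protected}. A vertex is \emph{ordinary} if it is unprotected and lies outside $S_1\cup S_2$. All but at most $3k_0+d$ vertices are ordinary. An oriented edge $ub$ of $H$ is \emph{$i$-spare} if $b$ is ordinary and $u$ is an unprotected vertex of $K_i\setminus(K_{3-i}\cup R_{3-i})$. By~\eqref{config}, the number of $i$-spare edges is $k_0d+O(\sigma d)$.

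Let $v\notin K_1\cup R_1\cup R_2$ be a protected vertex with $O(L)$ neighbours in~$K_1$. A \emph{move at $v$ towards $K_1$} is defined as follows. Choose a $1$-spare edge~$ub$. Choose an edge $va\in H$ such that $a\notin K_1$ and $a$ is not among the first $W+1$ neighbours of $v$ in~$K_2$.
\begin{itemize}\itemsep=0pt
\item If $v\notin K_2$, replace $va,ub$ by $vu,ab$.
\item If $v\in K_2$, also choose a $2$-spare edge $u'b'$, and replace $va,ub,u'b'$ by $vu,au',bb'$.
\end{itemize}
We require that the named vertices are distinct and that the new edges are not already present. Moves towards $K_2$ are defined symmetrically.

A move gives $v$ one more neighbour in~$K_1$. No other count of neighbours in $K_1$ or $K_2$ increases at a protected vertex. These counts decrease only at the ordinary vertices $b,b'$, and possibly at $v$, which keeps its first $W+1$ neighbours in~$K_2$. So no defect is created. The graphs $G_i[K_i\cup R_i]$ are unchanged. We will never make more than $O(\sigma L)$ moves, so~\eqref{config} is maintained.

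We now count the moves. There are $d-O(L)$ choices for~$a$. By~\eqref{config}, each of the conditions $vu,ab,bb'\notin H$ excludes $O(\sigma d)$ spare edges once the other choices are made, and so does distinctness. The condition $au'\notin H$ excludes $O(\sigma d^2)$ choices of $(a,u'b')$, since $O(\sigma d)$ edges join $K_2$ to the neighbourhood of~$v$. Up to a factor $1-O(d^{-0.1})$, there are therefore $d\cdot k_0d$ moves in the first case and $d(k_0d)^2$ in the second. Given $u$, a move can be undone in at most $N$ or $|K_2|dN$ ways, respectively. Hence, if $v$ starts with at most $w\leq3W$ neighbours in $K_1$, then $j\leq10L$ successive moves have gain at least
\begin{equation}\label{gain}
 \bigl((1-O(d^{-0.1}))\,\kappa\bigr)^j\,\frac{w!}{(w+j)!}.
\end{equation}
To \emph{repair} $v$ is to make $j=\lfloor\kappa\rfloor$ moves. This leaves $v$ with more than $2W$ neighbours in $K_1$, and has gain at least $d^{2-o(1)}$.

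\subsection{The expected number of clusters}

Let $\varPhi(k_1,k_2)$ be the expected number of far pairs when $m=0$. Put $\rho=k_0e^\kappa/n=d^{1+o(1)}$.

\begin{lemma}\label{first}
We have
\begin{itemize}\itemsep=0pt
\item[(a)] $\mu_k=\xi_k\exp\bigl(O(nd^{-2+o(1)})+o(1)\bigr)$;
\item[(b)] $\mu_{k-1}=(1+O(d^{-1/20}))\,\rho\,\mu_k$;
\item[(c)] $\varPhi(k_1-1,k_2)\geq(1-O(d^{-1/20}))\,\rho\,\varPhi(k_1,k_2)-e^{-\Omega(\sigma)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Given a good independent $k$-set $I$, put $K_1=I$ and $R_1=\emptyset$. By (G2) there are fewer than $\sigma'$ weak vertices. Protect and repair all the defects. Then $I$ becomes a $k$-cluster with empty residue. Summing over the possible sets of defects and using Lemma~\ref{crude}(a), we get
\[
 \mu_k\leq\E X_k\leq\bigl(1+d^{-2+o(1)}\bigr)^n\mu_k+e^{-\Omega(\sigma)}.
\]
With~\eqref{compare}, this proves~(a). In particular $|\log\mu_k|=o(\sigma)$.

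Next, take a good state and a vertex $v\in K_1\setminus(K_2\cup R_2)$ with no neighbour in~$S_1$. There are $k_0-O(\sigma)$ choices for~$v$. Remove $v$ from $K_1$, which makes $v$ the only defect. Then protect $v$ and make $j$ moves at it, where $W<j\leq10L$. The result is a state with parameters $(k_1-1,k_2)$ and a marked vertex having $j$ neighbours in~$K_1$. The sum of the gains~\eqref{gain} over $j$, with $w=0$, is $(1-O(d^{-1/20}))e^\kappa$. A state can be marked in at most $n$ ways. With Lemma~\ref{crude}, this proves (c) and the lower bound in~(b).

For the upper bound, let $T_j$ count the tuples $(G,K,R,v)$ of the following kind. The vertex $v\notin K\cup R$ has no neighbour in $R$ and exactly $j$ neighbours in~$K$. All conditions for $K$ to be a $(k-1)$-cluster with residue $R$ hold, except that $v$ may be a defect. For $j\geq1$, choose a neighbour $u\in K$ of $v$ and an oriented edge $ab$ avoiding $K\cup R\cup\{v\}$ with $va,ub\notin G$. Replace $vu,ab$ by $va,ub$. This shows that
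\[
 j\bigl(N-O(k_0d+d^2)\bigr)T_j\leq kd^2\,T_{j-1},
\]
and so $\sum_jT_j\leq(1+O(d^{-1/20}))e^\kappa T_0$. If $j=0$ then $K\cup\{v\}$ is a $k$-cluster, so $T_0\leq k\mu_k|\varOmega_0|$. On the other hand, $\sum_jT_j\geq(n-k-\sigma-\sigma d)\mu_{k-1}|\varOmega_0|$. The upper bound follows.
\end{proof}

\subsection{Subgraph counts in a random state}

A \emph{pattern} is a graph $F$ with at most $10\sigma$ vertices, in which each vertex $z$ has one of the following targets, with the corresponding weight~$\omega(z)$:
\[
\begin{array}{c|ccccc}
\text{target}&[n]&S_1&S_2&S_1\cap S_2&U\\ \hline
\text{weight}&n&k_0&k_0&\sigma&4m
\end{array}
\]
An \emph{embedding} of $F$ in a state is an injection $V(F)\to[n]$ that maps edges to edges of $H$ and each vertex into its target.

\begin{lemma}\label{pattern}
There is an absolute constant $C$ such that the total number of embeddings of a pattern $F$ in good states is at most
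\[
 (2\lambda)^{|E(F)|}\prod_{z\in V(F)}C\omega(z)
\]
times the number of all states.
\end{lemma}

\begin{proof}
Take a good state with an embedding, and call the vertices of the image \emph{roots}. Let $T$ be the smallest set that contains the roots and contains every component of $G_1[R_1]$ or $G_2[R_2]$ that it meets. Then $|T|\leq12\sigma$. Choose a spanning forest of $T$ with one root in each tree, using edges of $G_1[R_1]$ and $G_2[R_2]$.

Let $Y_i$ be a maximum independent set of $G_i[T\cap R_i]$, and let $Y_i'=(T\cap R_i)\setminus Y_i$. This graph has no nonempty core, so peeling $Y_i$ inside it deletes everything. Hence $|Y_i|\leq W|Y_i'|$.

We protect $T\cup U$ and change the state in three steps.
\begin{enumerate}\itemsep=0pt
\item Replace $K_i$ by $K_i\cup Y_i$ and $R_i$ by $R_i\setminus T$, for $i=1,2$.
\item Remove the edges $vw$ of $H[T]$ in turn. To do so, choose an oriented edge $ab$ with ordinary ends and $va,wb\notin H$, and replace $vw,ab$ by $va,wb$. There are at least $N/2$ choices and at most $d^2$ ways back. So each removal has gain at least $1/(2\lambda)$.
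\item Let $B_i$ be the set of vertices of $T\setminus K_i$ that now have at most $3W$ neighbours in~$K_i$. Repair each vertex of $B_i$ towards $K_i$, for $i=1,2$.
\end{enumerate}
The first two steps change $O(\sigma d)$ edges, and create weak vertices and defects only in~$T$. So~\eqref{config} holds throughout. The sets $B_i$ do not depend on the choices in step~2. After that step, a vertex of $T$ has at most one neighbour in $Y_i$, namely through a fixed square. Thus $B_i$ contains every vertex of $T\setminus Y_i$ that was originally weak for~$K_i$. In particular $Y_i'\subseteq B_i$.

At the end there are no defects. The new graph $G_i[R_i]$ is a union of components of the old one, and $|K_i|+\alpha(G_i[R_i])$ is unchanged. So we have reached a state. Call its clusters $K_1^*,K_2^*$.

The \emph{record} of this process consists of the embedding, the forest, the original graph $H[T]$, and the \emph{role} of each vertex of~$T$. The role says, for $i=1,2$, which of the sets $Y_i$, $Y_i'$, $B_i$ and the original $K_i$ contain the vertex. Put $\eps=d^{-1/(4W)}$. For a given record, the reciprocal of the total gain is at most
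\begin{equation}\label{record}
 (2\lambda)^{|E(H[T])|}\prod_{i=1}^2d^{-(2-o(1))|B_i|}
 \leq(2\lambda)^{|E(H[T])|}\prod_{i=1}^2d^{-1.5|B_i|}\,\eps^{|Y_i|}.
\end{equation}
It remains to sum the right side over the records that are compatible with a given final state. Each vertex has $O(1)$ possible roles. A vertex in $Y_i$ or in the original $K_i$ must lie in~$K_i^*$.

A root that was in $S_i$ lies in $K_i^*$ or carries a factor $d^{-1.5}$. We have $|K_i^*|=O(k_0)$, $|K_1^*\cap K_2^*|\leq4\sigma$ and $nd^{-1.5}\leq\sigma$. So summing over the position and role of the image of $z$ gives $O(\omega(z))$. The edges of $F$ give $(2\lambda)^{|E(F)|}$.

Every other vertex of $T$ lies in some $Y_i$ or~$Y_i'$. It is joined to its parent either by an edge of $H$, which carries a factor $2\lambda$, or by one of two edges of a fixed square. For any given parent, the sum over its position and role is therefore at most
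\[
 \theta=O\bigl(\lambda(\eps k_0+nd^{-1.5})+\eps\bigr)=o(1).
\]
The remaining edges of $H[T]$ contribute at most $(1+2\lambda)^{|T|^2}\leq2^{|T|}$. If $F$ has $r$ vertices, there are at most $2^{r+2j}$ plane forests with these roots and $j$ further vertices. Since $\sum_j2^{r+2j}2^{r+j}\theta^j\leq2\cdot4^r$, the lemma follows.
\end{proof}

\subsection{Near pairs}

Now let $k_1=k_2=k$. Let $\nu_m$ be the expected number of pairs that are not both good and far.

\begin{lemma}\label{near}
We have $\nu_0=O(\mu_k)$. If $d\leq n^{0.1}$ and $m_0/2\leq m\leq m_0$, then $\nu_m\leq\exp(-\Omega(L^2\log n))\,\mu_k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{crude}, we need only count near pairs whose first cluster is good. Lemma~\ref{pattern} for single states, together with~\eqref{densecount}, gives
\begin{equation}\label{Dtail}
 \E\bigl[\One_{D(G)=t}\cdot\#\{\text{good $k$-clusters of }G\}\bigr]\leq d^{-3t}\mu_k\qquad(t\geq0).
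\end{equation}

Fix a cluster $K$ of $G_1$ with residue $R$, and let $D=D(G_1)$. Let $\calK$ be the set of clusters of $G_2$ near~$K$. We claim that $|\calK|\leq d^D$. Each member of $\calK$ differs from $K$ in at most $3\sigma$ vertices, so $|\calK|\leq d^{4\sigma}$. If $K',K''\in\calK$ are distinct then, by maximality, $K'\cup K''$ is not independent in~$G_2$. The non-isolated vertices of $G_2[K'\cup K'']$ form a nonempty subset of $K'\triangle K''$, of size at most~$6\sigma$. This subset induces minimum degree more than $W$ in $G_2$, and hence at least $W$ in~$G_1$. Let $\varGamma$ be the union of all these subsets. The members of $\calK$ have distinct intersections with~$\varGamma$. If $|\varGamma|\leq4\sigma$ then $\varGamma$ is empty or dense, so $|\calK|\leq2^D$. Otherwise some of the subsets have a union of size in $(4\sigma,10\sigma]$, so $D>4\sigma$. This proves the claim. With~\eqref{Dtail} it gives $\nu_0=O(\mu_k)$.

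For the second statement, let $s$ be the number of edges of $G_2[K]$. They form a matching. Let $r$ be the number of edges of $G_1[R]$ missing from~$G_2$. Suppose that $\calK\neq\emptyset$, and let $I'$ be a completion in $G_2$ that witnesses this. Put $A=K\setminus I'$ and $B=I'\setminus(K\cup R)$. Then $s\leq|A|\leq\sigma$ and
\[
 k=|I'|\leq|K|-|A|+\alpha(G_1[R])+r+|B|,
\]
so $|B|\geq|A|-r$. In $G_1$, each vertex of $B$ has at least $W$ neighbours in~$A$. If $s>0$ and $r\leq s/2$, then $A$ together with $\lceil|A|/2\rceil$ vertices of $B$ is dense, and so $D\geq s$. Put $h=mk_0^2/(10n^2)=\Theta(L^2\log n)$. We have shown that $\calK\neq\emptyset$ implies
\[
 D\geq h\quad\text{or}\quad s\leq h\quad\text{or}\quad r\geq h/2 .
\]

By~\eqref{Dtail}, the case $D\geq h$ contributes $O(d^{-2h}\mu_k)$. If $D<h$ then $G_1[R]$ has fewer than $50\sigma$ edges, since otherwise a $\sigma$-set containing $R$ would be dense. By~\eqref{plant} with $j=m$, at the cost of a constant factor we may take $G_1\sim\Gnd$ and form the squares from $2m$ independent uniformly random oriented edges. Then $s$ is bounded below by a binomial variable with mean $\frac14m(|K|/n)^2\geq2h$. Similarly $r$ is bounded above by one with mean $O(m\sigma/N)=o(h)$. By Chernoff's bounds, the other two cases have probability $O(e^{-h/4})$ given $G_1$ and~$K$. Multiplying by $d^D$ and using~\eqref{Dtail} completes the proof.
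\end{proof}

\section{Variance bounds}\label{s:var}

\subsection{A Poincar\'e inequality}

The next lemma uses the Bochner method of Boudou, Caputo, Dai Pra and Posta~\cite{BCDP}, with a reduction to three positions as in Caputo~\cite{Caputo}. For related bounds on switch chains, see~\cite{FQW,Robertson,TY}. We give a proof because we need to allow forbidden edges.

\begin{lemma}\label{poincare}
Let $H$ be uniform on $\varOmega_m$, and let $f$ map $\varOmega_m$ to a Euclidean space. Then
\[
 \E\norm{f-\E f}^2\leq\frac2N\,\E\sum_{H'}\norm{f(H)-f(H')}^2,
\]
where the sum is over the graphs $H'\in\varOmega_m$ obtained from $H$ by one flip.
\end{lemma}

\begin{proof}
We may assume that $f$ is real. In this proof, an edge of $H$ is \emph{remote} from a vertex set if neither of its ends is in the set, or is adjacent to the set in $H$ or in a fixed square. All but $O(d^2)=o(N)$ edges are remote from any given six vertices.

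First we show that flips connect~$\varOmega_m$. The symmetric difference of distinct $H,H'\in\varOmega_m$ splits into closed alternating trails. A trail of length four can be removed by one flip. In a longer trail, take five consecutive edges $v_0v_1,\ldots,v_4v_5$ with $v_0v_1\in H$. Take an edge $zz'$ remote from $v_0,\ldots,v_5$, and make the flips
\[
 \{v_0v_1,zz'\}\to\{v_0z,v_1z'\},\quad
 \{v_1z',v_2v_3\}\to\{v_1v_2,v_3z'\},\quad
 \{v_3z',v_4v_5\}\to\{v_3v_4,v_5z'\}.
\]
They correct five pairs and change three others, so the symmetric difference shrinks.

Put $M=N-4m$. Let $\calW$ be the set of sequences $w\in[n]^M$ such that $w_1w_2,\ldots,w_{M-1}w_M$ lists the edges of a graph in~$\varOmega_m$. Every graph has the same number of sequences, and we regard $f$ as a function on~$\calW$. For a transposition $s$ of positions, let $\varDelta_sf(w)=f(w)-f(w\circ s)$ if $w\circ s\in\calW$, and $\varDelta_sf(w)=0$ otherwise. The operator $\varDelta_s$ is self-adjoint and $\varDelta_s^2=2\varDelta_s$. The sum $\varDelta=\sum_s\varDelta_s$ preserves the space of functions that depend only on the graph. By connectivity, its kernel in that space consists of the constants.

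Expand $\langle\varDelta f,\varDelta f\rangle$ as a sum of terms $\varDelta_sf(w)\varDelta_tf(w)$, and discard those with $s=t$. Group the others by the subgroup generated by $s$ and $t$, which has order $4$ or $6$, and by the orbit of $w$ under it. Call an orbit \emph{complete} if it lies in~$\calW$.

On a complete orbit of a group of order~$4$, the operators $\varDelta_s,\varDelta_t$ commute and are positive semidefinite, so the contribution is nonnegative. On a complete orbit of a group of order~$6$, the sum of the three operators $\varDelta_s$ has eigenvalues in $\{0,3,6\}$. Hence $\sum_{s\neq t}\varDelta_s\varDelta_t\succeq\sum_s\varDelta_s$ there, and the contribution is at least $\frac12\sum_{w,s}(\varDelta_sf(w))^2$. On an incomplete orbit, we bound each nonzero term below by $-\frac12(\varDelta_sf(w))^2-\frac12(\varDelta_tf(w))^2$.

Fix $w$ and $s$ with $\varDelta_sf(w)\neq0$, so that $s$ performs a flip on four distinct vertices. A third position on an edge remote from those vertices gives a complete orbit. So only $O(d^2)$ of the $M-2$ groups of order~$6$ containing $s$ give incomplete orbits. Now let $t$ be disjoint from $s$, with $\varDelta_tf(w)\neq0$ and $w\circ s\circ t\notin\calW$. If $t$ uses an edge used by $s$, then its other edge is not remote. Otherwise $s$ and $t$ create a common edge. In both cases there are $O(d^2)$ choices for~$t$. Therefore
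\[
 \langle\varDelta f,\varDelta f\rangle\geq\bigl(\tfrac12M-O(d^2)\bigr)\sum_s\langle\varDelta_sf,\varDelta_sf\rangle\geq\tfrac12N\langle f,\varDelta f\rangle .
\]
So the nonzero eigenvalues of $\varDelta$ on our space are at least~$N/2$. Each flip is performed by two transpositions, and the lemma follows.
\end{proof}

We also need the following classical fact~\cite{DS}. The Laplacian of the Johnson graph on the $r$-subsets of a $2r$-set has smallest nonzero eigenvalue~$2r$. Thus, for $r\geq1$ and any function $g$ on these subsets with mean zero,
\begin{equation}\label{johnson}
 \sum_A\norm{g(A)}^2\leq\frac1{4r}\sum_A\ \sum_{A':\,|A\triangle A'|=2}\norm{g(A)-g(A')}^2 .
\end{equation}

\subsection{Ladders}

For a function $g$ on $\{0,1\}^m$, let $\hat g(A)=\E_x\bigl[(-1)^{\sum_{i\in A}x_i}g(x)\bigr]$. Define a Euclidean norm by
\[
 \norm g_m^2=\E_{x,y}[g(x)g(y)]=\sum_{A\subseteq[m]}2^{-|A|}\hat g(A)^2 .
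\]
The first expression shows that $|g|\leq g'$ implies $\norm g_m\leq\norm{g'}_m$. For $H\in\varOmega_m$, let $f(H)$ be the function $x\mapsto Z_k(H^x)$. It is unchanged when the vertices outside $U$ are relabelled. Let $\psi_m=\E\norm{f(H)}_m^2$, which is the expected number of pairs with $k_1=k_2=k$.

\begin{lemma}\label{ladder}
With the sum as in Lemma~\ref{poincare},
\[
 \frac2N\,\E\sum_{H'}\norm{f(H)-f(H')}_m^2\leq O(d^{-0.1})\,\psi_m+n^{25}\nu_m .
\]
\end{lemma}

\begin{proof}
A \emph{ladder} $\varLambda$ of length $\ell\geq1$ is a sequence of $\ell+1$ pairs of vertices, called its rungs, with two properties. First, consecutive rungs are the two rungs of a square, and these $\ell$ squares are edge-disjoint from each other and from the fixed squares. Second, the $\ell-1$ inner rungs are disjoint from each other and from~$U$. An end rung is \emph{free} if it is disjoint from $U$ and from all other rungs. Each vertex lies in at most four squares of a ladder.

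Suppose that $H$ alternates on every square of~$\varLambda$. For a set $A$ of these squares, let $H_A$ be the result of flipping them, and put
\[
 \nabla_\varLambda f(H)=\sum_A(-1)^{|A|}f(H_A).
\]
Say that $\varLambda$ is \emph{stopped} in $H$ if neither end rung is free, or if the vertices of a free end rung have at least $d/3$ common neighbours. This property is the same for all the graphs~$H_A$. Let
\[
 q_\ell=\E\sum_\varLambda\norm{\nabla_\varLambda f(H)}_m^2,
\]
summed over the ladders of length $\ell$ on which $H$ alternates. Let $q_\ell^*$ be the part that comes from stopped ladders. The left side of the lemma is $q_1/N$.

\medskip\noindent{\bf Extending a ladder.}
Let $\{a,a'\}$ be a free end rung of $\varLambda$. Let $T$ be the set of vertices, outside the square containing this rung, that are adjacent to exactly one of $a,a'$. Since $a$ and $a'$ have the same degree, each is adjacent to $r=|T|/2$ of them. Divide the graphs that alternate on $\varLambda$ into classes, by fixing $T$ and all pairs other than those between $T$ and $\{a,a'\}$. A class corresponds to the $r$-subsets of~$T$.

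Complementing the $r$-subset is the same as exchanging the labels $a,a'$ and then flipping the end square. The first operation preserves $\nabla_\varLambda f$, and the second changes its sign. So $\nabla_\varLambda f$ has mean zero on each class. If $r<d/2$ then $\varLambda$ is stopped throughout the class. Otherwise we apply~\eqref{johnson}. Exchanging $b,b'\in T$ is a flip of the square with rungs $\{a,a'\}$ and $\{b,b'\}$, and appending $\{b,b'\}$ to $\varLambda$ gives a ladder. Each ladder of length $\ell+1$ arises from at most two of length~$\ell$. Hence $q_\ell\leq q_\ell^*+(2/d)\,q_{\ell+1}$. With $\ell_0=\lceil20(\log n)/L\rceil$, we obtain
\begin{equation}\label{iterate}
 q_1\leq\sum_{\ell<\ell_0}(2/d)^{\ell-1}q_\ell^*+(2/d)^{\ell_0-1}q_{\ell_0}.
\end{equation}

\medskip\noindent{\bf The clusters that contribute.}
Fix $x$ and a set~$K$. Suppose that $K$ is a $k$-cluster in one of the graphs $(H_A)^x$, and that some rung avoids $S(K)$ in that graph. Then the two vertices of this rung lie outside $K$ and have more than $W$ neighbours in $K$ in all of these graphs. Consider flipping a square that has this rung. Only edges at the rung change, and every other vertex keeps its number of neighbours in~$K$. So this flip never affects whether $K$ is a $k$-cluster, and $K$ contributes nothing to $\nabla_\varLambda f(H)(x)$.

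Let $f_\varLambda(H)(x)$ count the $k$-clusters $K$ of $H^x$ for which every rung meets~$S(K)$. We have shown that $|\nabla_\varLambda f(H)|\leq\sum_Af_\varLambda(H_A)$, and so
\[
 \norm{\nabla_\varLambda f(H)}_m^2\leq2^\ell\sum_A\norm{f_\varLambda(H_A)}_m^2 .
\]
Call a ladder \emph{active} for a pair if $H$ alternates on it and every rung meets both $S_1$ and~$S_2$. Then $q_\ell$ is at most $4^\ell$ times the expected total number, over all pairs, of active ladders of length~$\ell$. The same holds for $q_\ell^*$ and stopped active ladders.

\medskip\noindent{\bf Counting active ladders.}
The edges of $H$ in an active ladder form two walks of length~$\ell$, with $2\ell$ distinct edges. So there are at most $N^2d^{2\ell-2}$ such ladders. Hence the pairs counted by $\nu_m$ contribute at most $8N^2(8d)^{\ell_0-1}\nu_m\leq Nn^{25}\nu_m$ to~\eqref{iterate}.

For good far pairs we use Lemma~\ref{pattern}, averaged over $x$ and~$y$. Below, $C$ denotes an absolute constant that may change from line to line. In each rung, specify a vertex in $S_1$ and a vertex in $S_2$, possibly the same one. The product of the two weights is then $n\sigma$ or $k_0^2\leq n\sigma$. If the $2\ell+2$ vertices are distinct, the expected total is therefore at most
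\begin{equation}\label{open}
 C^\ell\lambda^{2\ell}(n\sigma)^{\ell+1}\psi_m\leq C^\ell n\sigma\,d^{0.9\ell}\psi_m .
\end{equation}
There are $O(\ell^4)$ ways in which vertices can coincide, since the inner rungs are disjoint. When vertices coincide we keep only one of their targets. This removes a weight of at least $\sigma$ from the bound.

A stopped ladder saves a factor $\sigma$ in every case. If neither end rung is free, then either two vertices coincide or both end rungs meet~$U$. The latter multiplies~\eqref{open} by $O((m/\sigma)^2)=O(1/\sigma)$. Suppose instead that a free end rung has at least $d/3$ common neighbours. Add four of them to the pattern, with target $[n]$, together with the eight new edges. They may coincide with vertices of the ladder, in $O(\ell^4)$ ways, which only lowers the bound. The bound is multiplied by $O((n\lambda^2)^4)$, while each ladder is now counted $\Omega(d^4)$ times. The net factor is $O((d/n)^4)=O(1/\sigma)$.

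Altogether, the good far pairs contribute to $q_1/N$ at most
\[
 \Bigl(\,\sum_{\ell\geq1}(Cd^{-0.1})^\ell+\sigma(Cd^{-0.1})^{\ell_0}\Bigr)\psi_m=O(d^{-0.1})\,\psi_m ,
\]
because $(Cd^{-0.1})^{\ell_0}\leq d^{-\ell_0/20}\leq1/n$.
\end{proof}

Exchanging two opposite vertices of a fixed square exchanges its matchings. So $\E f$ is a constant function, and by~\eqref{plant} its value is $(1+O(n^{-1/2}))\mu_k$. Lemmas~\ref{poincare} and~\ref{ladder} now give
\begin{equation}\label{psi}
 \psi_m\leq\bigl(1+O(d^{-0.1})\bigr)\mu_k^2+2n^{25}\nu_m .
\end{equation}

\section{Proofs of the main results}\label{s:proofs}

\subsection{The expected number of far pairs}

\begin{lemma}\label{farpairs}
If $\mu_k\geq1$ then $\varPhi(k,k)\leq(1+O(d^{-1/20}))\mu_k^2$.
\end{lemma}

\begin{proof}
{\bf Case 1.} Suppose that $d>n^{0.1}$, and let $k'=k-300$. By Lemma~\ref{first}(b), $\mu_{k'}\geq n^{29}$. So~\eqref{psi} with $m=0$ and Lemma~\ref{near} give $\varPhi(k',k')\leq(1+O(d^{-0.1}))\mu_{k'}^2$. Now apply Lemma~\ref{first}(c) $300$ times to each argument of the symmetric function $\varPhi$, and use Lemma~\ref{first}(b) again.

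\medskip\noindent{\bf Case 2.} Suppose that $d\leq n^{0.1}$. Let $m=m_0$ and $J=\lfloor\frac12\log_2n\rfloor$. By~\eqref{psi} and Lemma~\ref{near}, for $m-J\leq m'\leq m$,
\begin{equation}\label{known}
 \psi_{m'}\leq(1+O(d^{-0.1}))\mu_k^2,\qquad \nu_{m'}\leq\exp(-\Omega(L^2\log n))\mu_k^2 .
\end{equation}
For $H\in\varOmega_m$, let $\hat Z(A)$ be the Fourier coefficients of~$f(H)$. We will bound the number of far pairs in $H^x$ by the coefficients with $|A|<J$.

First we estimate those coefficients. The sum $\sum_{A\ni m}2^{-|A|}\hat Z(A)^2$ is $\frac18$ of the squared norm $\norm\cdot_{m-1}^2$ of the difference between the restrictions of $f(H)$ to $x_m=0$ and $x_m=1$. Apply~\eqref{plant} with $j=1$, and then Lemma~\ref{ladder} for $m-1$. By~\eqref{known}, the sum has expectation $O(\mu_k^2/N)$. The same holds for each coordinate. Also $\E\hat Z(\emptyset)^2\leq\psi_m$. Therefore
\begin{equation}\label{low}
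 \E\sum_{|A|<J}\hat Z(A)^2\leq\psi_m+O(2^Jm/N)\,\mu_k^2\leq(1+O(d^{-0.1}))\mu_k^2 .
\end{equation}

For a set $K$, let $\chi_K(x)$ be the indicator that $K$ is a $k$-cluster of~$H^x$. Let $\calJ(K)$ be the set of coordinates on which $\chi_K$ depends. As in the proof of Lemma~\ref{ladder}, if $\chi_K(x)=1$ and $i\in\calJ(K)$, then both rungs of the $i$-th fixed square meet $S(K)$ in~$H^x$. Call $K_1,K_2$ \emph{linked} if $|\calJ(K_1)\cap\calJ(K_2)|\geq J$.

We bound the effect of linked pairs with Lemma~\ref{pattern}, applied to patterns consisting of $2J$ disjoint edges. Count the $J$-sequences whose rungs all meet both $S_1$ and $S_2$, in all good states. After division by $N^{2J}$, the total is at most
\begin{equation}\label{Jsquares}
 \bigl(C\lambda^2(n\sigma)^2/N^2\bigr)^J\leq(Cd^{-2.2})^J
\end{equation}
times the number of states. Note also that $2^J\binom mJ\leq(Cd^2)^J=\exp(O(L\log n))$, and that $(Cd^{-0.2})^J=O(1/n)$.

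Sum over the $\binom mJ$ possible sets of $J$ common coordinates. Use~\eqref{plant} with $j=m$, then~\eqref{Jsquares} and Lemma~\ref{crude}(b) for~$\varOmega_0$. This shows that the expected number of linked far pairs of clusters of $H^x$ is at most $O(1/n)\varPhi(k,k)+e^{-\Omega(\sigma)}$. Hence
\begin{equation}\label{unlinked}
 (1-O(n^{-1/2}))\,\varPhi(k,k)\leq\E\sum_{K_1,K_2\text{ not linked}}\E_x[\chi_{K_1}\chi_{K_2}]+e^{-\Omega(\sigma)}.
\end{equation}

We have $\hat\chi_K(A)=0$ unless $A\subseteq\calJ(K)$. So, by Parseval's identity, the sum in~\eqref{unlinked} equals
\begin{equation}\label{parseval}
 \sum_{|A|<J}\hat Z(A)^2-\sum_{K_1,K_2\text{ linked}}\ \sum_{|A|<J}\hat\chi_{K_1}(A)\hat\chi_{K_2}(A).
\end{equation}
For a linked pair, every $A$ that contributes lies in a $J$-subset $B$ of $\calJ(K_1)\cap\calJ(K_2)$. Also $|\hat\chi_K(A)|\leq\E_x\chi_K$. Let $Z_B(x)$ count the $k$-clusters $K$ of $H^x$ such that $S(K)$ meets all rungs of the fixed squares indexed by~$B$. Then the double sum in~\eqref{parseval} has absolute value at most
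\[
 2^J\sum_{|B|=J}(\E_xZ_B)^2 .
\]

By symmetry it is enough to consider the set $B$ of the last $J$ coordinates. Jensen's inequality gives
\[
 (\E_xZ_B)^2\leq\E_{x_B}\norm{Z_B(\,\cdot\,,x_B)}_{m-J}^2 .
\]
By~\eqref{plant} with $j=J$, and~\eqref{Jsquares} for $\varOmega_{m-J}$, the right side has expectation at most $2(Cd^{-2.2})^J\psi_{m-J}+2\nu_{m-J}$. In view of~\eqref{known}, the double sum in~\eqref{parseval} therefore has expectation $O(\mu_k^2/n)$. Combining this with~\eqref{low} and~\eqref{unlinked} completes the proof.
\end{proof}

\subsection{Concentration}

\begin{proof}[Proof of Theorem~\ref{clusters}]
Part (a) is contained in Lemma~\ref{first}.

For (b), let $k^+=\lceil k_0+2\eta\rceil$. By~\eqref{compare} and~\eqref{xiratio}, $\E X_{k^+}=d^{-\Omega(\eta)}$. So, by~\eqref{densecount} and Lemma~\ref{crude}(a), the following all hold with probability $1-O(d^{-3})$: $\alpha(G)<k^+$, $D(G)=0$, and every independent set with size between $k$ and $k^+$ is good. On this event, Lemma~\ref{exists} shows that $\alpha(G)\geq k$ implies $Z_j\geq1$ for some $k\leq j<k^+$. The sum of $\mu_j$ over this range is at most $2\mu_k$, by Lemma~\ref{first}(b).

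For (c), we have $\E Z_k^2\leq\varPhi(k,k)+\nu_0$. Now apply Lemmas~\ref{near} and~\ref{farpairs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $d\leq n^{0.7}$]
We may assume that $d$ is large. Let $k$ be the largest integer with $|k-k_0|\leq\eta$ and $\mu_k\geq d^{1/2}$. By Theorem~\ref{clusters}(a) and~\eqref{xiratio}, this integer exists and equals $k_0+O(1+nd^{-2+o(1)})$. Moreover $\mu_{k+2}\leq d^{-1/2+o(1)}$. So part (b) gives $\Prob(\alpha(G)\geq k+2)\leq d^{-1/2+o(1)}$. Part (c) and Chebyshev's inequality give
\[
 \Prob(\alpha(G)<k)\leq\Prob(Z_k=0)=O(d^{-1/20}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tight}]
Choose $d_0$ so that, for $d\geq d_0$, the theorem of~\cite{DSS} applies and the probability in Theorem~\ref{main} exceeds~$\frac12$. Given $\eps$, Theorem~\ref{main} allows $C(\eps)=1$ for all but finitely many~$d$. For each remaining $d\geq d_0$, the sequence $\alpha(G)-n\alpha_\star+c_\star\log n$ is tight. Since $\alpha(G)$ is within $1$ of $k(n,d)$ with probability more than $\frac12$, the difference $k(n,d)-n\alpha_\star+c_\star\log n$ is bounded in~$n$. So $\alpha(G)-k(n,d)$ is tight as well.
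\end{proof}

\end{document}
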